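\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Existence of fat connections on contact fiber bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lerman showed that a contact connection on a contact fiber bundle
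defines a contact structure on the total space precisely when it is
fat. We prove that over a base of dimension at least four a fat
connection exists if and only if the pull-back of the tangent bundle of
the base admits a complex structure. This follows from a parametric
$h$-principle for foliations by contact submanifolds, which holds in
every contact manifold, tight or overtwisted. Over oriented surfaces the
existence statement holds for all bundles with a given closed connected
fiber if and only if the fiber is non-orderable. The applications
concern associated bundles and the $C^0$-approximation of hyperplane
fields by contact structures.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Suppose that the fibers of a bundle $F\to M\stackrel{\pi}{\to}B$ carry
contact structures. Is there a contact structure on $M$ which induces
them? Lerman \cite{Lerman} translated this into a question about
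curvature. A hyperplane field on $M$ inducing the given structures
determines a connection, and the field is contact exactly when the
connection is fat. For an associated bundle $P\times_GF$, with a
connection coming from $P$, his main theorem identifies this condition
with Weinstein's fatness \cite{Weinstein} along the image of the moment
map. These results test a given connection. They leave open which
bundles have a connection that passes the test, and this is the question
we answer here:

\smallskip
{\em If $\dim B\geq4$, a fat connection exists if and only if the vector
bundle $\pi^*TB$ admits a complex structure.}
\smallskip

\noindent
Nothing is assumed about the fiber or the structure group. For closed
$M$ we also determine which contact structures arise. Every contact
structure in the appropriate homotopy class of almost contact structures
does, up to isotopy, and the overtwisted fat connections are classified
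by the complex structures on $\pi^*TB$ (Theorem~\ref{thm-fat}). The
bound on $\dim B$ is optimal for fibers of every dimension
(Proposition~\ref{prop-surface}).

The earlier existence results for closed manifolds that we know of use
special features of the fiber or the base. The constructions of
\cite{Lerman} and \cite{BGO} need a fat principal bundle. Bourgeois
\cite{Bourgeois} used open books to treat $F\times T^2$, and hence
$F\times T^{2n}$. Gironella \cite{Gironella} extended this construction
within the framework of contact fiber bundles. Giroux \cite{Giroux}
settled the case of circle bundles over surfaces, where the answer is an
inequality of Milnor--Wood type. The theorem of Borman, Eliashberg and
Murphy \cite{BEM} provides contact structures on $M$, but says nothing
about their restrictions to the fibers.

We supply this missing control. Theorem~\ref{thm-main} says that a
contact form can be deformed, through contact forms, until it restricts
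to a prescribed contact form on all the leaves of a foliation of
codimension at least four, provided there is no homotopical obstruction.
For a single leaf the corresponding statement is Gromov's theorem on
isocontact embeddings \cite{Gromov}, \cite[Theorem 12.3.1]{EM}. Datta
and Mukherjee \cite{DM} classified foliations by contact submanifolds of
{\em open} contact manifolds up to integrable homotopy. In our theorem
the manifold may be closed, and both the foliation and the structures on
its leaves are prescribed.

The method descends from Nash \cite{Nash}. As in Gromov's treatment of
isocontact maps, we break a change of a 1-form into terms $\rho\,dg$ and
realize each term by a rapid rotation. The point of this paper is that a
rotation in two directions conormal to the foliation restores the
contact condition on all of $M$ (Proposition~\ref{prop-twist}).

\begin{remark}
All hyperplane fields in this paper are co-oriented, and all
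contactomorphisms preserve co-orientations.
\end{remark}

\subsection*{A note on notation}

The manifold $M$ has no boundary, and $\dim M=2m+1$. We write $E^\circ$
for the annihilator of a subbundle $E\subset TM$, and $d\alpha^m$ for
$(d\alpha)^m$. ``Near $A$'' means on some neighborhood of $A$.

A {\bf family} is parametrized by a compact manifold $Z$, possibly with
corners. Families of differential forms are smooth in the parameter, $d$
differentiates along $M$ only, and supports are taken in $M\times Z$. We
usually leave the parameter out of the notation. In particular, ``over
$K$'' for $K\subset M$ means on $K\times Z$. Throughout,
$\lambda:[0,1]\to[0,1]$ is a smooth function equal to $0$ near $0$ and
to $1$ near $1$.

\section{What are the homotopical obstructions?}

\begin{definition}
A {\bf contact fiber bundle} is a fiber bundle $\pi:M\to B$ together
with a hyperplane subbundle $\xi^\nu$ of the vertical bundle
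$\cV=\ker d\pi$ which is a contact structure on each fiber. A hyperplane
field $\xi\subset TM$ is {\bf compatible} if $\xi\cap\cV=\xi^\nu$, with
the same co-orientation.
\end{definition}

A compatible field $\xi=\ker\alpha$ determines a connection $\cH$, the
$d\alpha$-orthogonal complement of $\xi^\nu$ in $\xi$. Its parallel
transport, where defined, preserves $\xi^\nu$
\cite[Lemma 2.3]{Lerman}. The connection is {\bf fat} if its curvature,
paired with $\alpha$, is a nondegenerate 2-form on $\cH$. By
\cite[Proposition 3.1]{Lerman} this holds if and only if $\xi$ is
contact. So fat connections are the same as compatible contact
structures. If we fix a section $\beta$ of $\cV^*$ defining $\xi^\nu$,
they are also the same as contact forms $\alpha$ with
$\alpha|_\cV=\beta$.

The last description makes sense for foliations. Let $\cF$ be a
foliation of $M$ with leaves of dimension $2k+1$, $k\geq0$, and let
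$\beta$ be a section of $T^*\cF$ which is a contact form on each leaf.

An {\bf almost contact structure} on a vector space of dimension $2m+1$
is a pair $(a,\omega)$, consisting of a 1-form and a 2-form, with
$a\wedge\omega^m\neq0$. Let $\cA\to M$ be the bundle of these structures
on the tangent spaces. Let $\cA_\beta\subset\cA$ be the subbundle of the
pairs which restrict to $(\beta,d\beta)$ on $T\cF$. A contact form
$\alpha$ gives a section $j\alpha=(\alpha,d\alpha)$ of $\cA$.

\begin{lemma}\label{lem-linear}
Let $E\subset V$ be odd-dimensional vector spaces and $(b,\tau)$ an
almost contact structure on $E$. The almost contact structures
$(a,\omega)$ on $V$ which restrict to $(b,\tau)$ correspond
diffeomorphically to the triples $(\cH,\ell,\Omega)$, where $\cH$ is a
complement of $E$, $\ell\in(V/E)^*$, and $\Omega$ is a nondegenerate
2-form on $V/E$.
\end{lemma}

\begin{proof}
Let $R\in E$ be the vector with $b(R)=1$ and $\iota(R)\tau=0$. Given
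$(a,\omega)$, let $\cH$ be the $\omega$-orthogonal complement of
$\ker b$ in $\ker a$. Identify $\cH$ with $V/E$, and put
$\ell=\omega(R,\cdot)|_\cH$ and $\Omega=\omega|_\cH$. Since
$V=\R R\oplus\ker b\oplus\cH$, these data determine $(a,\omega)$, and
every triple occurs.
\end{proof}

The choices of $\cH$ and $\ell$ are contractible. Hence homotopy classes
of sections of $\cA_\beta$ correspond bijectively to homotopy classes of
complex structures $J$ on $TM/T\cF$. We write $\sigma_J$ for a section
in the class corresponding to $J$. A contact form $\alpha$ extending
$\beta$ has {\bf type} $J$ if $j\alpha$ is in this class.

\begin{definition}
A {\bf formal solution} is a pair $(\alpha,\sigma)$, where $\alpha$ is a
contact form on $M$ and $\sigma_t$, $t\in[0,1]$, is a continuous path of
continuous sections of $\cA$ such that $\sigma_0=j\alpha$ and $\sigma_1$
is a section of $\cA_\beta$. It is {\bf genuine} at the points where
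$\sigma_t$ does not depend on $t$.
\end{definition}

Where a formal solution is genuine we have $\alpha|_{T\cF}=\beta$. In a
family of formal solutions, $\sigma$ is only required to be continuous
in the parameter.

\section{How far can a contact form be deformed?}

In this section we deform a contact form while keeping its restriction
to the leaves of an auxiliary foliation fixed.

\begin{definition}\label{def-adm}
Let $\cE$ be a foliation of codimension at least $4$ and $\beta$ a
1-form along its leaves. The pair $(\cE,\beta)$ is {\bf admissible} in
each of the following three cases. In each case we attach to every
1-form $\gamma$ on $M$ extending $\beta$ a section $\kappa(\gamma)$ of
$(T\cE)^\circ$.
\begin{enumerate}
\item[(a)] The form $\beta$ is contact on the leaves. We put
$\kappa(\gamma)=0$.
\item[(b)] The leaves are points. We put $\kappa(\gamma)=\gamma$.
\item[(c)] The form $\beta$ is nowhere zero, and the kernel of
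$d\beta|_{\ker\beta}$ is spanned by a given nowhere zero vector field
$w$ with $\iota(w)d\beta=0$. We put $\kappa(\gamma)=\iota(w)d\gamma$.
\end{enumerate}
\end{definition}

Fix a Riemannian metric. For a compactly supported 1-form $\delta$, or a
family of them, put
$$
\|\delta\|=\sup|\delta|+
\sup\{|\iota(v)d\delta|\mid v\in T\cE,\ |v|=1\}.
$$
On compact sets $\kappa$ is continuous with respect to this norm.

A contact form $\alpha$ defines a skew-symmetric pairing $\Lambda$ on
$T^*M$ by
$$
\Lambda(\mu,\nu)\,\alpha\wedge d\alpha^m
=m\,\alpha\wedge\mu\wedge\nu\wedge d\alpha^{m-1}.
$$
Its kernel is $\R\alpha$, and it induces on $(\ker\alpha)^*$ the
symplectic form dual to $d\alpha$.

\begin{lemma}\label{lem-rank}
Let $(\cE,\beta)$ be admissible and let $\alpha$ be a contact form
extending $\beta$. The restriction of $\Lambda$ to $(T\cE)^\circ$ has
kernel $\R\kappa(\alpha)$ and rank at least $4$.
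\end{lemma}

\begin{proof}
The kernel is as stated in case (b). In the other cases put
$\xi=\ker\alpha$ and $D=T\cE\cap\xi$. Restriction to $\xi$ identifies
$(T\cE)^\circ$ with the annihilator of $D$ in $\xi^*$, and $d\alpha$
identifies the latter with the symplectic orthogonal $D^\perp$. The
kernel in question corresponds to $D\cap D^\perp$, which is $0$ in case
(a) and $\R w$ in case (c). In all cases the rank is an even number not
less than $\operatorname{codim}\cE-1\geq3$.
\end{proof}

The function $\rho$ in the next proposition need not be small in any
sense.

\begin{proposition}\label{prop-twist}
Let $(\cE,\beta)$ be admissible and let $\alpha$ be a family of contact
forms extending $\beta$. Let $g$ be a function without critical points
on an open set $U\subset M$, constant along the leaves of $\cE|_U$, and
let $(T\cE)^\circ=\R\,dg\oplus\cJ$ over $U$. Let $\rho$ be a compactly
supported function on $U\times Z$, and suppose that
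$$
dg\notin\R\kappa(\alpha)\quad\text{on }\supp\rho .
$$
Then for every neighborhood $O$ of $\supp\rho$ there are families of
sections $\delta_\eps$ of $\cJ$, compactly supported in $O$, such that
$\|\delta_\eps\|=O(\eps)$ and
$$
\alpha_\eps=\alpha+\rho\,dg+\delta_\eps
$$
is a family of contact forms for all small $\eps>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-rank}, after shrinking $O$ we can find a section $c$
of $\cJ$ over $O$ with $\Lambda(dg,c)=1$. On the $\Lambda$-orthogonal
complement of $dg$ and $c$ in $(T\cE)^\circ$ the pairing has rank at
least $2$. So near each point of $O$ there are sections $\mu,\nu$ with
$$
\Lambda(dg,\mu)=\Lambda(dg,\nu)=0,\qquad\Lambda(\mu,\nu)=1 .
$$
Subtracting multiples of $dg$, we may take them in $\cJ$. Choose
finitely many such local pairs, indexed by $l=1,2,\dots$, and cut-off
functions $\psi_l$ supported in their domains, with $\sum\psi_l^2=1$ on
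$\supp\rho$. Replace the $l$-th pair by
$(\mu_l,\nu_l)=(2\rho\psi_l\mu/l,\ \psi_l\nu)$. These sections of $\cJ$
have compact support in $O$, and
\begin{equation}\label{eq-pairs}
\Lambda(dg,\mu_l)=\Lambda(dg,\nu_l)=0,\qquad
\sum_l l\,\Lambda(\mu_l,\nu_l)=2\rho .
\end{equation}
For $s\in\R/2\pi\mathbb Z$ define
$$
\theta=\sum_l\bigl(\cos(ls)\,\mu_l+\sin(ls)\,\nu_l\bigr).
$$
A dot will denote the derivative in $s$, and $d\theta$ is computed with
$s$ fixed. We set
$$
\delta_\eps=(\eps\theta+\eps^2hc)\big|_{s=g/\eps^2},
$$
where $h$ is a function, periodic in $s$ and compactly supported in $O$,
which will be chosen below. Then
\begin{equation}\label{eq-ddelta}
d\delta_\eps=\eps^{-1}dg\wedge\dot\theta+\dot h\,dg\wedge c
+\eps\,d\theta+\eps^2d(hc).
\end{equation}
The forms $dg$, $\dot\theta$ and $c$ vanish on $T\cE$, so
$\|\delta_\eps\|=O(\eps)$.

Now expand $\alpha_\eps\wedge d\alpha_\eps^m$ in powers of $\eps$. The
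first term of (\ref{eq-ddelta}) can occur at most once in a product, and
it kills every other term containing $dg$. With
$v=\alpha\wedge d\alpha^m$ we get
\begin{equation}\label{eq-expand}
\alpha_\eps\wedge d\alpha_\eps^m
=\eps^{-1}\Lambda(dg,\dot\theta)\,v+(v+\dot h\,v+L+Q)+O(\eps),
\end{equation}
where
\begin{align*}
L&=\rho\,dg\wedge d\alpha^m
 +m\,\alpha\wedge d\rho\wedge dg\wedge d\alpha^{m-1},\\
Q&=-m\,dg\wedge\theta\wedge\dot\theta\wedge d\alpha^{m-1}
 +m(m-1)\,\alpha\wedge dg\wedge\dot\theta\wedge d\theta
 \wedge d\alpha^{m-2}.
\end{align*}
The first term of (\ref{eq-expand}) vanishes by (\ref{eq-pairs}).

We claim that the mean $\overline Q$ of $Q$ over $s$ is $-L$. Put
$\Theta=\sum_l l\,\mu_l\wedge\nu_l$. The mean of
$\theta\wedge\dot\theta$ is $\Theta$. The mean of
$\dot\theta\wedge d\theta$ is
$\sum_l\frac l2(\nu_l\wedge d\mu_l-\mu_l\wedge d\nu_l)=\frac12d\Theta$.
Therefore
\begin{equation}\label{eq-mean}
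\overline Q=-m\,dg\wedge\Theta\wedge d\alpha^{m-1}
+\tfrac{m(m-1)}2\,\alpha\wedge dg\wedge d\Theta\wedge d\alpha^{m-2}.
\end{equation}
We use two algebraic identities:
\begin{align}
m\,dg\wedge\Theta\wedge d\alpha^{m-1}
 &=2\rho\,dg\wedge d\alpha^m,\label{eq-id1}\\
(m-1)\,\alpha\wedge dg\wedge\Theta\wedge d\alpha^{m-2}
 &=2\rho\,\alpha\wedge dg\wedge d\alpha^{m-1}.\label{eq-id2}
\end{align}
By (\ref{eq-pairs}) it suffices to check them at a point of $O$, with
$\mu\wedge\nu$ in place of $\Theta$ and $\Lambda(\mu,\nu)$ in place of
$2\rho$, for covectors $\mu,\nu$ which are $\Lambda$-orthogonal to $dg$.
Choose a basis $\alpha,p_1,q_1,\dots,p_m,q_m$ of the cotangent space
with $d\alpha=\sum p_i\wedge q_i$ and $dg-p_1\in\R\alpha$. Then $\mu$
and $\nu$ lie in the span of $dg$, $\alpha$ and the $p_i,q_i$ with
$i\geq2$. For a pair $(p_i,q_i)$ both identities are immediate. For
every other unordered pair of these vectors both sides are zero.

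Taking $d$ of (\ref{eq-id2}) gives
\begin{multline*}
(m-1)\bigl(dg\wedge\Theta\wedge d\alpha^{m-1}
+\alpha\wedge dg\wedge d\Theta\wedge d\alpha^{m-2}\bigr)\\
=2\rho\,dg\wedge d\alpha^m
-2\,\alpha\wedge d\rho\wedge dg\wedge d\alpha^{m-1}.
\end{multline*}
Multiplying by $m/2$ and using (\ref{eq-id1}), we see that the second
term of (\ref{eq-mean}) equals
$\rho\,dg\wedge d\alpha^m-m\,\alpha\wedge d\rho\wedge dg\wedge
d\alpha^{m-1}$. The first term equals $-2\rho\,dg\wedge d\alpha^m$. This
proves the claim.

Since $L+Q$ has mean zero, the equations $\dot h\,v=-(L+Q)$ and
$h|_{s=0}=0$ define a periodic function $h$ with compact support in $O$.
With this choice (\ref{eq-expand}) reads
$\alpha_\eps\wedge d\alpha_\eps^m=v+O(\eps)$, uniformly on the compact
set where $\alpha$ has been changed.
\end{proof}

The hypothesis of Proposition~\ref{prop-twist} involves the contact form
only through $\kappa(\alpha)$, and the conclusion controls
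$\kappa(\alpha_\eps)$. So the proposition can be iterated, although
$d\alpha_\eps$ is very large.

\begin{proposition}\label{prop-approx}
Let $(\cE,\beta)$ be admissible and let $O\subset M\times Z$ be open.
Let $\gamma_t$, $t\in[0,1]$, be a smooth path of families of 1-forms
extending $\beta$. Suppose that $\gamma_0$ is contact and that
$\gamma_t-\gamma_0$ has compact support in $O\times(0,1]$. In cases {\rm
(b)} and {\rm (c)} suppose also that $\kappa(\gamma_t)$ is nowhere zero.

Then there is a smooth path $\alpha_t$ of families of contact forms
extending $\beta$, such that $\alpha_t-\gamma_0$ has compact support in
$O\times(0,1]$ and $\sup_t\|\alpha_t-\gamma_t\|$ is as small as we wish.
\end{proposition}

\begin{proof}
Let the support of $\gamma_t-\gamma_0$ lie in $C\times[t_0,1]$, with
$C\subset O$ compact and $t_0>0$. At any point of $C\times[0,1]$ we can
choose transverse coordinates for $\cE$ none of whose differentials lies
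in $\R\kappa(\gamma_t)$. Hence there are finitely many functions
$\psi_l(x,z,t)$, with sum $1$ on $C\times[0,1]$, each compactly
supported over a foliated chart with transverse coordinates
$g_{l1},g_{l2},\dots$, such that
$$
dg_{li}\notin\R\kappa(\gamma_t)\quad\text{on }\supp\psi_l .
$$
In cases (b) and (c), compactness and the assumption
$\kappa(\gamma_t)\neq0$ give a number $e>0$ such that this remains true
when $\gamma_t$ is replaced by an extension of $\beta$ at distance less
than $e$ in the norm $\|\cdot\|$. In case (a) any $e$ will do.

For an integer $N$ and $1\leq r\leq N$ define functions $\rho_{rli}$ on
$M\times Z\times[0,1]$ by
$$
\psi_l\bigl(x,z,\tfrac{r-1}Nt\bigr)\,
\bigl(\gamma_{rt/N}-\gamma_{(r-1)t/N}\bigr)=\sum_i\rho_{rli}\,dg_{li}.
$$
They are supported in $C\times[t_0,1]$, and
$\gamma_t=\gamma_0+\sum\rho_{rli}\,dg_{li}$. Order the terms
lexicographically. The partial sum preceding a term with first index $r$
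differs from $\gamma_{(r-1)t/N}$ by $O(1/N)$ in the $C^1$ norm. Fix $N$
so that all these differences have norm $\|\cdot\|$ less than $e/2$.

Starting from $\gamma_0$, add the terms one at a time by
Proposition~\ref{prop-twist}, with parameter space $Z\times[0,1]$ and
with errors supported in $O\times(0,1]$. Choose each $\eps$ so small
that the norms of all the errors add up to less than $e/2$ and less than
the desired accuracy. When the term $\rho_{rli}\,dg_{li}$ is reached,
the current contact form is within $e$ of $\gamma_{(r-1)t/N}$. So the
hypothesis of Proposition~\ref{prop-twist} holds on $\supp\rho_{rli}$.
The last form obtained is $\alpha_t$.
\end{proof}

\section{When can the leaves be made contact?}

We return to a foliation $\cF$ with leaves of dimension $2k+1$ and a
leafwise contact form $\beta$. In this section $\cF$ has codimension at
least $4$. We will correct a contact form in one chart at a time, and
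within a chart in one leaf direction at a time.

\subsection*{Flags}

By Darboux's theorem with parameters, $M$ is covered by foliated charts
$U$ with coordinates $x_1,\dots,x_{2m+1}$ in which $T\cF$ is spanned by
$\partial_1,\dots,\partial_{2k+1}$ and $\beta$ is the restriction of
$$
\beta_0=dx_1+x_2\,dx_3+\dots+x_{2k}\,dx_{2k+1}.
$$
For $0\leq i\leq2k+1$ let $E_i$ be the span of
$\partial_1,\dots,\partial_i$. Let $\cA_i\subset\cA|_U$ consist of the
pairs which agree with $(\beta_0,d\beta_0)$ on $E_i$. Thus
$\cA_0=\cA|_U$ and $\cA_{2k+1}=\cA_\beta|_U$.

The pair $(E_i,\beta_0|_{E_i})$ is admissible. It falls under case (a)
for odd $i$, under case (b) for $i=0$, and under case (c) with
$w=\partial_i$ for even $i\geq2$. In the last case a 1-form $\gamma$
which agrees with $\beta_0$ on $E_i$ has
\begin{equation}\label{eq-kappa}
\kappa(\gamma)=\sum_{r>i}\frac{\partial b_r}{\partial x_i}\,dx_r,
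\qquad b_r=\gamma(\partial_r).
\end{equation}
For even $i$ we also define $\kappa:\cA_i\to E_i^\circ\smallsetminus0$,
by $\kappa(a,\omega)=a$ if $i=0$ and
$\kappa(a,\omega)=\iota(\partial_i)\omega$ otherwise. Then
$\kappa(j\alpha)=\kappa(\alpha)$. Put
$$
H=\{\mu\in E_i^\circ\mid\mu(\partial_{i+1})>0\},\qquad
\cA_i^+=\kappa^{-1}(H).
$$
For odd $i$ put $\cA_i^+=\cA_i$.

\begin{lemma}\label{lem-flag}
Let $0\leq i\leq2k$.
\begin{enumerate}
\item The bundle $\cA_{i+1}$ is a fiberwise strong deformation retract
of $\cA_i^+$.
\item Let $i$ be even. Over a compact space, every fiberwise homotopy in
$E_i^\circ\smallsetminus0$ lifts to $\cA_i$ with prescribed initial
value. The lift can be taken stationary wherever the homotopy is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $i=0$ rescale $a$. Otherwise let $r$ be the odd number among $i$
and $i-1$, and describe $\cA_r$ by the triples $(\cH,\ell,\Omega)$ of
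Lemma~\ref{lem-linear}. Write $\cH$ as the graph of a linear map $S$
from the span of $\partial_{r+1},\dots,\partial_{2m+1}$ to $E_r$. Then
$\cA_{r+1}$ is given by
$$
S\partial_{r+1}=0,\qquad\ell(\partial_{r+1})=0 .
$$
Inside it, $\cA_{r+1}^+$ is given by
$\Omega(\partial_{r+1},\partial_{r+2})>0$, and $\cA_{r+2}$ by
$$
S\partial_{r+2}=-x_{r+1}\partial_1,\qquad\ell(\partial_{r+2})=0,\qquad
\Omega(\partial_{r+1},\partial_{r+2})=1 .
$$
The retractions move these values of $S$ and $\ell$ along straight lines
and, in the second case, rescale $\Omega$.

(2) The linear automorphisms which fix $E_i$ pointwise and preserve the
span of the remaining $\partial_r$ act on $\cA_i$. They act on
$E_i^\circ$ as its full linear group, and $\kappa$ is equivariant. If
$\mu'$ is close to $\mu\neq0$, the automorphism
$\nu\mapsto\nu+\langle\nu,\mu\rangle|\mu|^{-2}(\mu'-\mu)$ of $E_i^\circ$
takes $\mu$ to $\mu'$, and it is the identity when $\mu'=\mu$. Subdivide
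the homotopy finely and compose these automorphisms.
\end{proof}

\subsection*{Correcting one coefficient}

We need the following case of Gromov's relative parametric $h$-principle
for open ample relations \cite[\S2.4]{Gromov},
\cite[Theorem 18.4.1]{EM}. The relation below is ample because
$\R^q\smallsetminus0$ is connected and has convex hull $\R^q$.

\begin{lemma}[Gromov]\label{lem-gromov}
Let $W$ be an open subset of a Euclidean space with coordinates $x_r$,
and let $C$ be a closed subset of $V=W\times Z\times[0,1]$. Let
$q\geq2$, let $b^0:V\to\R^q$ be smooth, and let
$f:V\to\R^q\smallsetminus0$ be continuous, with
$f=\partial b^0/\partial x_i$ near $C$. Then there is a smooth map $b$,
equal to $b^0$ near $C$, such that $\partial b/\partial x_i$ is nowhere
zero and is homotopic to $f$, relative to a neighborhood of $C$, through
nowhere zero maps.
\end{lemma}

\begin{lemma}\label{lem-step}
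Let $0\leq i\leq2k$ and $K\subset W\subset U$, with $K$ compact and $W$
open. Let $(\alpha,\sigma)$ be a family of formal solutions, genuine
near a closed set $A\subset M\times Z$, such that $\sigma_t$ takes
values in $\cA_i$ over $W$ for all $t$. Then there are a compact
neighborhood $K'\subset W$ of $K$ and a path $\alpha_t$ of families of
contact forms, with $\alpha_0=\alpha$ and with $\alpha_t=\alpha$ outside
a compact subset of $(W\times Z)\smallsetminus A$, such that:
\begin{enumerate}
\item $\alpha_t$ agrees with $\beta_0$ on $E_i$ over $W$;
\item $\alpha_1$ agrees with $\beta_0$ on $E_{i+1}$ near $K'$;
\item if $i$ is even, then over $K'$ the paths $\kappa(\alpha_t)$ and
$\kappa(\sigma_t)$ are homotopic through paths in
$E_i^\circ\smallsetminus0$ which start at $\kappa(\alpha)$ and end in
$H$, by a homotopy which is stationary near $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
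Choose compact sets $K',K_1,K_2\subset W$ so that each of $K,K',K_1,K_2$
lies in the interior of the next. Let $\chi_1$ be a cut-off function
equal to $1$ near $K'$ and supported in $\Int K_1$. Let $\chi_2$ be one
equal to $1$ near $K_1$ and supported in $\Int K_2$. For a 1-form
$\gamma$ write $u(\gamma)=(\beta_0-\gamma)(\partial_{i+1})$. Note that
$u(\alpha)=0$ near $A$.

If $i$ is odd, apply Proposition~\ref{prop-twist} to the foliation $E_i$
of $W$, with parameter space $Z\times[0,1]$ and
$$
g=x_{i+1},\qquad\rho=\lambda(t)\chi_1u(\alpha),\qquad
\cJ=E_{i+1}^\circ .
$$
Its hypothesis holds because $\kappa=0$. Take the error to be supported
away from $A$ and from $t=0$. It vanishes on $E_{i+1}$, so we obtain (1)
and (2).

Now let $i$ be even. We first find a suitable path of 1-forms, not
necessarily contact. The form $\gamma^*=\alpha+u(\alpha)\,dx_{i+1}$
agrees with $\beta_0$ on $E_{i+1}$, so $\kappa(\gamma^*)\in H$. Also
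$\kappa(\sigma_1)\in H$. Let $\kappa_t$ be the path $\kappa(\sigma_t)$
followed by the segment from $\kappa(\sigma_1)$ to $\kappa(\gamma^*)$,
parametrized by $[0,1]$ so as to be constant near both ends. Put
$$
\gamma^0_t=\alpha+\lambda(t)\chi_2(\gamma^*-\alpha).
$$
Let $C$ be the set of points $(x,z,t)\in W\times Z\times[0,1]$ which
satisfy at least one of the conditions
$$
t=0;\qquad(x,z)\in A;\qquad x\notin\Int K_2;\qquad
t=1\text{ and }x\in K_1 .
$$
Near $C$ we have $\kappa(\gamma_t^0)=\kappa_{\chi_2t}$. There is a
smooth path $\gamma_t$ of 1-forms, agreeing with $\beta_0$ on $E_i$ and
with $\gamma_t^0$ near $C$, such that $\kappa(\gamma_t)$ is nowhere zero
and is homotopic to $\kappa_{\chi_2t}$ in $E_i^\circ\smallsetminus0$
relative to a neighborhood of $C$. For $i=0$ we obtain it by smoothing
$\kappa_{\chi_2t}$. For $i\geq2$ we obtain it from (\ref{eq-kappa}) and
Lemma~\ref{lem-gromov}. Over $K_1$ the path $\kappa(\gamma_t)$ then has
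the property stated in (3).

Next apply Proposition~\ref{prop-approx} to $\gamma_t$, with
$O=(W\times Z)\smallsetminus A$. We get a path of contact forms
$\alpha_t'$ satisfying (1). If the approximation is close enough, the
segments from $\kappa(\gamma_t)$ to $\kappa(\alpha_t')$ avoid $0$, and
for $t=1$ they lie in $H$ over $K_1$. So $\alpha'_t$ satisfies (3) over
$K_1$.

It remains to achieve (2). Since $\kappa(\alpha_1')(\partial_{i+1})>0$
on the compact set $K_1\times Z$, there is a constant $N$ such that
$$
\kappa(\alpha'_1)(\partial_{2m+1})<N\,\kappa(\alpha'_1)(\partial_{i+1})
$$
there. Then $g=x_{i+1}+Nx_{2m+1}$ satisfies
$dg\notin\R\kappa(\alpha_1')$ over $K_1$. Apply
Proposition~\ref{prop-twist} to $\alpha_1'$ with this $g$, with
$\rho=\lambda(t)\chi_1u(\alpha_1')$ and $\cJ=E_{i+1}^\circ$, again
keeping the error away from $A$ and from $t=0$. This gives a path of
contact forms starting at $\alpha_1'$. Near $K'$ its restriction to
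$E_{i+1}$ is exactly $(1-\lambda(t))\alpha_1'+\lambda(t)\beta_0$. Hence
its endpoint satisfies (2), and its image under $\kappa$ stays in $H$
over $K'$. Let $\alpha_t$ be $\alpha_t'$ followed by this path.
\end{proof}

\subsection*{The $h$-principle}

\begin{theorem}\label{thm-main}
Let $\cF$ be a foliation of $M$ of codimension at least $4$, and let
$\beta$ be a leafwise contact form. Let $A\subset M\times Z$ be closed.
Every family of formal solutions which is genuine near $A$ can be
deformed, through families of formal solutions and without change near
$A$, to a family which is genuine everywhere.
\end{theorem}

\begin{proof}
Let $K$ be a compact subset of a chart $U$ as above. It is enough to
make the family genuine near $A\cup(K\times Z)$ by a deformation which
is stationary near $A$ and outside a compact subset of $U\times Z$.
Indeed, we may then apply this successively to a locally finite
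collection of charts whose compact subsets cover $M$, enlarging $A$ each
time.

We show by induction on $i$ that after such a deformation all the
$\sigma_t$ take values in $\cA_i$ over a neighborhood $W$ of $K$. For
$i=0$ there is nothing to prove. Assume the statement for some
$i\leq2k$, and take $\alpha_t$ and $K'$ from Lemma~\ref{lem-step}.
Define $\tau_t=j\alpha_{-t}$ for $-1\leq t\leq0$ and $\tau_t=\sigma_t$
for $0\leq t\leq1$. Let $\chi$ be a cut-off function with compact
support in $W$, equal to $1$ on $K'$ and wherever some $\alpha_t$
differs from $\alpha$. The pairs
$$
(\alpha_s,\sigma^s),\qquad\sigma^s_t=\tau_{(1+s\chi)t-s\chi},\qquad
s\in[0,1],
$$
form a deformation of the required kind.

Over $K'$ the path $\sigma^1$ lies in $\cA_i$, and both its ends lie in
$\cA_{i+1}$. Suppose $i$ is even. The path $\kappa(\sigma^1_t)$ is the
reverse of $\kappa(\alpha_t)$ followed by $\kappa(\sigma_t)$. By
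Lemma~\ref{lem-step}(3) it is homotopic, with fixed ends, to a path in
$H$, namely the path traced by the endpoints in that homotopy. By
Lemma~\ref{lem-flag}(2), $\sigma^1$ is therefore homotopic over $K'$,
with fixed ends, to a path in $\cA_i^+$. For odd $i$ it already lies in
$\cA_i^+$. In both cases Lemma~\ref{lem-flag}(1) then deforms it, with
fixed ends, to a path in $\cA_{i+1}$. All these homotopies are
stationary near $A$, where $\sigma^1$ is a constant path in $\cA_\beta$.
Extend the resulting homotopy to $M$ by multiplying its parameter by a
cut-off function equal to $1$ near $K$ and supported in $\Int K'$. This
completes the induction.

We have now arranged that $\sigma_t$ takes values in $\cA_\beta$ over a
neighborhood $W$ of $K$ for all $t$. Choose a cut-off function $\chi$
with compact support in $W$, equal to $1$ near $K$. The paths
$t\mapsto\sigma_{(1-s\chi)t}$ start at $j\alpha$ and end in $\cA_\beta$
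for every $s\in[0,1]$. For $s=1$ they are constant near $K$.
\end{proof}

\begin{remark}
Take $M$ closed, $Z$ a disc and $A=M\times\partial Z$. The theorem then
says that the space of contact forms extending $\beta$ is weakly
homotopy equivalent to the space of formal solutions. That is, the
condition $\alpha|_{T\cF}=\beta$ adds only homotopy theory to the study
of the space of contact forms on $M$.
\end{remark}

\section{When does a contact fiber bundle have a fat connection?}

We use the following results of Borman, Eliashberg and Murphy
\cite[Theorems 1.1 and 1.2]{BEM}. For open manifolds the first is due to
Gromov.
\begin{itemize}
\item Every section of $\cA$ is homotopic to $j\alpha$ for some contact
form $\alpha$. If $M$ is closed and connected, $\alpha$ may be taken
overtwisted.
\item Let $M$ be closed and connected, and fix a contact germ along an
embedded disc which makes it an overtwisted disc. Among the structures
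with this germ, the inclusion of contact structures into almost contact
structures is a weak homotopy equivalence.
\end{itemize}
In \cite{BEM} the forms are considered up to conformal equivalence. This
makes no difference, since the choice of representatives is
contractible.

For a contact fiber bundle we take $\cF$ to be the foliation by fibers,
so that $TM/T\cF=\pi^*TB$.

\begin{theorem}\label{thm-fat}
Let $(\pi:M\to B,\xi^\nu)$ be a contact fiber bundle with $\dim B\geq4$.
\begin{enumerate}
\item A fat connection exists if and only if $\pi^*TB$ admits a complex
structure. Every complex structure $J$ occurs as the type of a fat
connection.
\item Let $M$ be closed. A contact structure $\ker\alpha$ on $M$ is
isotopic to a compatible one of type $J$ if and only if $j\alpha$ is
homotopic to $\sigma_J$ in $\cA$. The compatible structure can then be
chosen arbitrarily $C^0$-close to any given compatible hyperplane field.
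\item Let $M$ be closed and connected. The type gives a bijection from
the path components of the space of overtwisted compatible contact
structures to the homotopy classes of complex structures on $\pi^*TB$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Necessity follows from Lemma~\ref{lem-linear}. Given $J$, there is
by \cite{BEM} a contact form $\alpha$ together with a homotopy from
$j\alpha$ to $\sigma_J$. This is a formal solution, and
Theorem~\ref{thm-main} deforms it to a genuine one. During the
deformation the endpoint $\sigma_1$ stays in $\cA_\beta$, so the result
has type $J$.

(2) The condition is clearly necessary. If it holds,
Theorem~\ref{thm-main} joins $\alpha$ through contact forms to a form
$\alpha'$ of type $J$ extending $\beta$. After smoothing the path,
Gray's stability theorem gives the isotopy. Now let $\gamma$ be any
1-form extending $\beta$. Apply case (a) of
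Proposition~\ref{prop-approx} to
$\gamma_t=\alpha'+\lambda(t)(\gamma-\alpha')$. It joins $\alpha'$,
through contact forms extending $\beta$, to a form as close to $\gamma$
as we wish.

(3) Surjectivity follows from (2) and \cite{BEM}. For injectivity, let
$\alpha_0,\alpha_1$ be overtwisted contact forms extending $\beta$, and
let $\tau$ be a path of sections of $\cA_\beta$ from $j\alpha_0$ to
$j\alpha_1$. We claim that $\tau$ is homotopic in $\cA$, with fixed
ends, to a path of contact forms.

The two forms induce the same orientation, and their overtwisted discs
have contactomorphic ball neighborhoods. An isotopy and a rescaling
therefore deform $\alpha_1$ to a form which equals $\alpha_0$ on a ball
$D$ containing an overtwisted disc in its interior. Append this path of
contact forms to $\tau$. Over $D$ the resulting path is a loop. The
components of the fiber of $\cA$ have the homotopy type of
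$SO(2m+1)/U(m)$, which is simply connected, so we may make the path
constant over $D$. The second result of \cite{BEM} quoted above now
proves the claim.

After smoothing the path of contact forms and reparametrizing, the
homotopy in the claim is a family of formal solutions with $Z=[0,1]$,
genuine near $M\times\partial Z$. Theorem~\ref{thm-main} turns it into a
path from $\alpha_0$ to $\alpha_1$ of contact forms extending $\beta$.
\end{proof}

\begin{remark}
For tight structures Theorem~\ref{thm-main} reduces the classification
of fat connections to questions about the space of all contact forms on
$M$. It does not answer those questions.
\end{remark}

\subsection*{Bundles over surfaces}

A path $\phi_s$ of contactomorphisms of $(F,\ker\alpha^F)$ is {\bf
positive} if $\alpha^F(\partial_s\phi_s)>0$. A closed contact manifold
is {\bf non-orderable} if it has a contractible positive loop of
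contactomorphisms, and {\bf orderable} otherwise \cite{EP}. The link
between positive loops and contact fibrations over surfaces is well
known (see \cite{Presas}, \cite{CPS}), and we claim no novelty for the
next argument. We include it because it shows exactly when
Theorem~\ref{thm-fat}(1) extends to the remaining dimension.

\begin{proposition}\label{prop-surface}
For a closed connected contact manifold $(F,\ker\alpha^F)$ the following
are equivalent:
\begin{enumerate}
\item it is non-orderable;
\item every contact fiber bundle with this fiber over a closed oriented
surface has a fat connection;
\item the trivial bundle $F\times S^2\to S^2$ has a fat connection.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi$ be a compatible hyperplane field, and map the square
$I^2=[0,1]^2$, with coordinates $(s,t)$, to the base. Trivialize the
pulled back bundle by parallel transport, first along the edge $t=1$ and
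then along the segments on which $s$ is constant. The pull-back of $\xi$
becomes
$$
\ker(\alpha^F+G\,ds),\qquad G:F\times I^2\to\R,\quad G|_{t=1}=0 .
$$
It is contact exactly where $\partial_tG\neq0$.

Assume (3). Choose a smooth map $I^2\to S^2$ which sends the boundary to
a point, is constant to infinite order there, and maps the interior
diffeomorphically onto the complement of that point. The trivialization
above differs from the product one by contactomorphisms $\phi_{s,t}$,
which are the identity on the edges $s=0$, $s=1$ and $t=1$. So
$\phi_s=\phi_{s,0}$ is a contractible loop. The function $G|_{t=0}$ is a
positive multiple of $\alpha^F(\partial_s\phi_s)$, and $\partial_tG$ has
constant sign over the open square. Hence $\phi_s$ or its reverse is
positive for $0<s<1$. The product of this loop with its shift by $1/2$
is a contractible positive loop. This proves (1).

Assume (1), and triangulate the base. Call a compatible field good over
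a point if $\partial_tG>0$ on the fiber there, in oriented coordinates
$(s,t)$. Adding $N(t-\frac12)\chi$ to $G$, with $\chi\geq0$ a cut-off
function, increases $\partial_tG$ by $N\chi$ along the line $t=\frac12$.
Using this first at the vertices and then along the edges, we make the
field good near the 1-skeleton. It remains to treat an embedded square
$I^2$ near whose boundary the field is good.

For $s$ near $0$ and $1$ we then have $G|_{t=0}<0$. Traverse a
contractible positive loop, based at the identity, many times, coming to
rest near $s=0$ and $s=1$. We obtain a contractible loop $\psi_s$, with
$\psi_s^*\alpha^F=e^{f_s}\alpha^F$, such that
$$
h_s:=e^{-f_s}\alpha^F(\partial_s\psi_s)>G|_{t=0}\quad\text{for all }s .
$$
Extend it to a family $\Psi_{s,t}$ of contactomorphisms, equal to
$\psi_s$ near $t=1$ and to the identity near the other three edges. Near
$\partial I^2$ the pull-back of our field by $\Psi$ is
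$\ker(\alpha^F+G'ds)$, where $\partial_tG'>0$ and
$G'|_{t=1}=h_s>G'|_{t=0}$. Such a germ extends to a function on
$F\times I^2$ with $\partial_tG'>0$. Pushing forward by $\Psi$ gives a
field which is good over $I^2$ and unchanged near its boundary. This
proves (2), and (3) is a special case of (2).
\end{proof}

The standard $\R P^{2k+1}$ is orderable for every $k\geq0$ \cite{EP}.
The bundle $\R P^{2k+1}\times S^2\to S^2$ has formal solutions by
\cite{BEM}. So Theorems~\ref{thm-main} and \ref{thm-fat} fail in
codimension two for every $k$. On the other hand the standard spheres
$S^{2k+1}$, $k\geq1$, are non-orderable \cite{EKP}.

\section{Application 1: associated bundles and products}

Applied to the bundles in the main theorem of \cite{Lerman},
Theorem~\ref{thm-fat} gives existence with no condition on the principal
bundle or on the moment map.

\begin{corollary}\label{cor-assoc}
Let a Lie group $G$ act by contactomorphisms on $(F,\xi^F)$. Let
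$P\to B$ be any principal $G$-bundle over an almost complex manifold of
dimension at least $4$. Then $P\times_GF$ has a contact structure which
induces $\xi^F$ on every fiber.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-fat}(1) with $\xi^\nu=P\times_G\xi^F$.
\end{proof}

The resulting connection is in general not induced from $P$, as the
first example shows.

\begin{example}
Every principal circle bundle over an almost complex manifold $B$ of
dimension at least $4$ has a contact structure transverse to the fibers.
Thus Giroux's inequality \cite{Giroux} has no analogue for the Euler
class in higher dimensions. An invariant structure of this kind would
give a symplectic form on $B$. So the transverse contact structures on
$S^1\times S^6$, for instance, are never invariant.
\end{example}

\begin{example}
Let $(F,\xi^F)$ be any contact manifold and let $\dim B\geq4$. The
product $F\times B$ has a contact structure inducing $\xi^F$ on every
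fiber if and only if $B$ is almost complex. For necessity, restrict
$\pi^*TB$ to a slice $\{x\}\times B$. Thus $F\times S^6$ always has such
a structure. The manifold $F\times S^4$ never has one, although it is
almost contact.
\end{example}

\begin{example}
Let $F$ and $B$ be closed, with $\dim B\geq4$, and let $\xi$ be a
contact structure on $F\times B$ inducing $\xi_0$ on the fibers. Let
$\xi_1$ be a contact structure on $F$ which is homotopic to $\xi_0$ as
an almost contact structure. By Lemma~\ref{lem-linear}, the almost
contact structure of $\xi$ is homotopic to the direct sum of that of
$\xi_0$ with a nondegenerate form on $\pi^*TB$. The same then holds with
$\xi_1$ in place of $\xi_0$. By Theorem~\ref{thm-fat}(2), $\xi$ is
isotopic to a structure which induces $\xi_1$ on all the fibers. In
particular, for connected $F$ of dimension at least $3$, all the fibers
can be made overtwisted without changing the isotopy class of $\xi$.
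\end{example}

\section{Application 2: approximation of hyperplane fields}

Eliashberg and Thurston \cite{ET} proved that an oriented
$C^2$-foliation by surfaces of a closed oriented 3-manifold is a
$C^0$-limit of contact structures, except for the foliation of
$S^1\times S^2$ by spheres. In higher dimensions Bertelson and Meigniez
\cite{BM} deformed certain foliations into contact structures. The case
of Proposition~\ref{prop-approx} in which the leaves are points settles
the question of $C^0$-approximation in these dimensions.

\begin{theorem}\label{thm-dense}
Let $M$ be closed, with $\dim M\geq5$, and let $\eta$ be a continuous
hyperplane field on $M$.
\begin{enumerate}
\item If a contact structure $\xi$ is homotopic to $\eta$ as a
hyperplane field, then $\eta$ is a $C^0$-limit of contact structures
isotopic to $\xi$.
\item The field $\eta$ is a $C^0$-limit of contact structures if and
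only if it admits a complex structure as a vector bundle.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We may assume that $\eta$ is smooth. Choose a smooth path of nowhere
zero 1-forms $\gamma_t$, constant near $t=0$, with $\ker\gamma_0=\xi$
and $\ker\gamma_1=\eta$. Apply case (b) of
Proposition~\ref{prop-approx} and Gray's theorem.

(2) Nearby hyperplane fields are isomorphic as vector bundles, so the
condition is necessary. If it holds, $\eta$ is homotopic to a contact
structure by \cite{BEM}, and (1) applies.
\end{proof}

\begin{remark}
Theorem~\ref{thm-dense} gives no control of the conformal symplectic
structures on the approximating fields. It is therefore consistent with
the obstructions of Gironella and Yu \cite{GY}, which concern
$C^1$-approximations with such control.
\end{remark}

\begin{corollary}
Let $(M,\xi)$ be a closed contact manifold of dimension at least $5$,
and let $X$ be a nowhere zero vector field. Then $\xi$ is isotopic to a
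contact structure positively transverse to $X$ if and only if $X$ is
homotopic, through nowhere zero fields, to a Reeb field of $\xi$.
\end{corollary}

\begin{proof}
The fields positively transverse to a given hyperplane field form a
convex set, which gives necessity. Conversely, the condition implies
that the orthogonal complement of $X$ in any metric is homotopic to
$\xi$. Apply Theorem~\ref{thm-dense}(1) to this complement.
\end{proof}

\end{document}
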